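\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bla}{\bar\lambda}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Convex integration with optimal regularity]{Convex integration with optimal regularity for active scalar equations}
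\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that active scalar equations with a smooth symbol that is not odd have, in every dimension, nonzero continuous solutions with compact support in time that belong to $L^p_tC^\alpha_x$ whenever $\alpha<\max\{1/3,1/p\}$. This range is optimal, except possibly for the endpoint $\alpha=1/3$, $p\geq3$. In particular, uniqueness fails in $L^1_tC^\alpha_x$ for all $\alpha<1$. The solutions are smooth outside a set of times of the least possible dimension. Porous media and magnetostrophic models are included.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of non-unique weak solutions to the active scalar equations
\begin{align}
\theta_t+u\cdot\n\theta&=0,\label{ase}\\
u&=T[\theta],\label{law}
\end{align}
for a scalar of zero mean on $\T^n=\R^n/2\pi\Z^n$, $n\geq2$. The operator $T$ annihilates constants and is given by
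$$
\widehat{T[\theta]}(\xi)=m(\xi)\hat\theta(\xi),\qquad \xi\in\Z^n\setminus\{0\}.
$$
The symbol $m:\R^n\setminus\{0\}\to\mathbb{C}^n$ is positively homogeneous of degree zero, with $m(-\xi)=\overline{m(\xi)}$ and $\xi\cdot m(\xi)=0$. Thus $u$ is real and divergence-free, and the even part of $m$ is $\re m$. By a weak solution we mean a pair of \emph{bounded} functions $(\theta,u)$ satisfying \eqref{law} for a.e.\ $t$, and $\theta_t+\diver(\theta u)=0$ in the sense of distributions.

Two classical facts limit how regular a non-unique solution can be. If $T$ is bounded on $L^2$, then solutions in $L^1_t\mathrm{Lip}_x$ are determined by their data, by the energy estimate for the difference. If $\theta,u\in L^3_tC^\alpha_x$ with $\alpha>1/3$, then $\|\theta(t)\|_{L^2}$ is conserved, by the argument of Constantin, E and Titi \cite{cet}.

In the opposite direction, following De Lellis and Sz\'ekelyhidi \cite{ds} and C\'ordoba, Faraco and Gancedo \cite{cfg}, Shvydkoy \cite{shv} constructed bounded solutions with $|\theta|=1$ on a time interval and $\theta=0$ outside it. He assumed that $m$ is even and that its values at the points where it is a $C^1$-immersion span $\R^n$. For porous media see also \cite{sz}. Isett and Vicol \cite{iv} obtained solutions with compact support in time of class $C^\alpha$, $\alpha<1/(1+4n)$, when the even part of $m$ spans $\R^n$. The best exponent known to us is due to Zhao \cite[Appendix D]{zhao}. Using the Newton--Nash scheme of Giri and Radu \cite{gr}, he sketches a proof that every $\alpha<1/3$ can be reached for even symbols in dimensions two and three.

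Below $p=3$ the natural threshold in $L^p_tC^\alpha_x$ is no longer $1/3$, and it rises to the Lipschitz class at $p=1$. Questions of this kind have been studied for the Euler and Navier--Stokes equations. Cheskidov and Luo \cite{cl} found non-unique Euler flows in $L^1_tC^{1-}_x$, but their construction does not give bounded solutions. Bulut, Huynh and Palasek \cite{bhp} reached $L^1_tC^{1/2-}_x$ with continuous solutions of the hypodissipative system. De Rosa and Haffter \cite{dh} proved that the singular times of a non-conservative $C^\beta$ Euler flow have dimension at least $2\beta/(1-\beta)$. They conjectured that this is sharp, and came arbitrarily close to $\frac12+\frac{\beta}{1-\beta}$. Our main result gives the optimal exponents for active scalars, along with the analogue of this conjecture.

\begin{theorem}\label{t:main}
Suppose that there is a two-dimensional subspace $\Pi\subset\R^n$, spanned by integer vectors, such that
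\begin{itemize}
\item[(i)] $T$ is bounded in the $C^{1/2}$ norm on functions with spectrum in $\Pi$;
\item[(ii)] $m|_\Pi$ is $C^\infty$ near a point $\xi_0\in\Pi\setminus\{0\}$ at which $\re m(\xi_0)$ is not orthogonal to $\Pi$.
\end{itemize}
Then for every $\beta\in[0,1/3]$ there is a nonzero weak solution on $\R\times\T^n$, vanishing for $t\notin(0,1)$, such that
\begin{enumerate}
\item $\theta$ and $u$ are continuous, and belong to $C^\alpha_{t,x}$ for all $0<\alpha<\beta$;
\item $\theta,u\in L^p_tC^\alpha_x$ for all $1\leq p\leq\infty$ and $0<\alpha<\beta+\dfrac{1-3\beta}{p}$;
\item $\theta$ and $u$ are $C^\infty$ outside $\Sigma\times\T^n$, where $\Sigma$ is a compact set of Hausdorff dimension at most $\dfrac{2\beta}{1-\beta}$.
\end{enumerate}
\end{theorem}

Conditions (i) and (ii) hold for every symbol that is smooth away from the origin and not odd. Indeed, one can take $\Pi$ spanned by integer vectors $\xi_0,\zeta$ with $\re m(\xi_0)\cdot\zeta\neq0$. No evenness, immersion or spanning condition is needed.

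For $\beta=1/3$ we obtain a single solution lying in $C^\alpha$ for all $\alpha<1/3$. For $\beta=0$ we obtain a continuous solution lying in $L^1_tC^\alpha_x$ for all $\alpha<1$, which is smooth outside a set of times of dimension zero. The next proposition, which adapts arguments of \cite{cet,isett-time,dh}, shows that the exponents are sharp. In it $C^0$ stands for $L^\infty$ and $C^1$ for $\mathrm{Lip}$.

\begin{proposition}\label{p:rigid}
For a weak solution, $\|\theta(t)\|_{L^2}$ is constant for a.e.\ $t$ in each of the following cases:
\begin{itemize}
\item[(a)] $\theta,u\in L^3_tC^\alpha_x$ with $\alpha>1/3$;
\item[(b)] $\theta,u\in L^\infty_tC^\beta_x\cap L^p_tC^\alpha_x$ with $0\leq\beta<1/3$, $1\leq p<3$ and $\alpha=\beta+(1-3\beta)/p$;
\item[(c)] $\theta,u\in C^\beta_{t,x}$ with $0<\beta<1/3$, and they are smooth outside a closed set of times of zero $\frac{2\beta}{1-\beta}$-dimensional Hausdorff measure.
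\end{itemize}
\end{proposition}

By (c), the dimension of $\Sigma$ in Theorem \ref{t:main} is exactly $2\beta/(1-\beta)$. Combining the cases $\beta=0$ and $\beta=1/3$ of the theorem with (a) and (b), we get the following.

\begin{corollary}\label{c:iff}
Assume \textup{(i)} and \textup{(ii)}. Let $1\leq p\leq\infty$ and $0<\alpha\leq1$, with $\alpha\neq1/3$ if $p\geq3$. A nonzero weak solution with compact support in time and $\theta,u\in L^p_tC^\alpha_x$ exists if and only if $\alpha<\max\{1/3,1/p\}$.
\end{corollary}

Theorem \ref{t:main} will be deduced from an $h$-principle. For a function $d$ of zero mean let
$$
|d|_*=\inf\{\|J\|_\infty:\ \diver J=d\}.
$$

\begin{theorem}\label{t:h}
Suppose that $T$ is bounded on $C^{1/2}(\T^n)$, and that $m$ is $C^\infty$ near nonzero integer vectors $\xi_1,\dots,\xi_n$ for which the $\re m(\xi_l)$ form a basis of $\R^n$. Let $f\in C^\infty([0,1]\times\T^n)$ have zero mean at all times and solve \eqref{ase}--\eqref{law} near $t=0$ and $t=1$. Then for any $\beta\in[0,1/3]$ and $\varrho>0$ there is a weak solution on $[0,1]$ with properties \textup{(1)--(3)}, which equals $f$ near $t=0$ and $t=1$ and satisfies $\sup_t|\theta(t)-f(t)|_*\leq\varrho$.
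\end{theorem}

For such symbols every smooth datum therefore launches infinitely many global continuous solutions lying in $L^1_tC^\alpha_x$ for all $\alpha<1$. Some spanning condition is needed for an $h$-principle, as shown in \cite{iv}.

The proof works with exact smooth solutions that are allowed to jump at finitely many times. A jump $\diver J$ is removed by the mean flux of a few waves of amplitude $a$, which act one after another during a time $\tau$ with $|J|\approx a^2\tau$. Each wave solves the equation to arbitrarily high order for as long as it is fully switched on. Significant new jumps thus appear only while waves are being switched on or off. At frequency $\la$ and amplitude $\la^{-\beta}$ this leaves about $\la^{2\beta}$ intervals of length $\la^{\beta-1}$, and these two numbers give (2) and (3).

Several ingredients are borrowed. Gluing of exact solutions is due to Isett \cite{isett}, and its use to confine singular times to Buckmaster, Colombo and Vicol \cite{bcv}. The flux of a single wave and its lack of self-interaction at leading order are from \cite{iv}, and Lemma \ref{l:micro} is a version of the microlocal lemma there. Separation of waves in time is used in \cite{gr,zhao}, and repeated correction at a fixed frequency goes back to K\"all\'en \cite{kallen}. High-order expansions of oscillating solutions belong to nonlinear geometric optics; see \cite{chev}, and \cite{cmz} for porous media.

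\begin{example}
The incompressible porous media equation has the symbol $m(\xi)=|\xi|^{-2}\xi_n\xi-(0,\dots,0,1)$. It is smooth and even, and its range spans $\R^n$. Both theorems apply in every dimension.
\end{example}

\begin{example}
The magnetostrophic symbol considered in \cite{shv} is unbounded on the sphere. On the plane $\xi_1=0$, however, it equals
$$
m(\xi)=\frac{(\xi_2\xi_3|\xi|^2,\ \xi_2^3\xi_3,\ -\xi_2^4)}{\xi_3^2|\xi|^2+\xi_2^4},
$$
which is smooth, so Theorem \ref{t:main} applies with $\xi_0=(0,1,1)$. It still applies if $m$ is redefined to be zero for $\xi_3=0$, as in \cite{iv}, because subtraction of the $x_3$-average is bounded on $C^{1/2}$.
\end{example}

We close with the limitations of these results. The endpoint $\alpha=1/3$, $p\geq3$, excluded from Corollary \ref{c:iff}, is not decided here. Our solutions are continuous, so they do not share the property $|\theta|=1$ with those of \cite{shv}, and our hypotheses do not cover symbols that are merely $C^1$. Lastly, a condition like (ii) cannot be dispensed with: for the surface quasi-geostrophic equation, whose symbol is odd, bounded solutions conserve the $\dot H^{-1/2}$ norm \cite{iv}.

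\section{Smooth solutions}

In this and the next two sections we assume the hypotheses of Theorem \ref{t:h}. We write $e_l=\re m(\xi_l)$, and $Z=\sum_lZ_le_l$ for the expansion of a vector field in this basis. The operator $\cR=\n\Delta^{-1}$, taken to be zero on constants, is a convolution with an integrable kernel.

For $\la\geq2$ let
$$
\|f\|_{j,\la}=\sum_{i=0}^j\la^{-i}\left(\|\n^if\|_\infty+\la^{-1/2}[\n^if]_{C^{1/2}}\right).
$$
This decreases in $\la$, and it is the $C^{j,1/2}(\R^n)$ norm of $f(\cdot/\la)$. The usual estimates for H\"older norms hence hold uniformly in $\la$. In particular $\|\n f\|_{j,\la}\leq\la\|f\|_{j+1,\la}$ and
\begin{equation}\label{prod}
\|fg\|_{j,\la}\leq C_j\left(\|f\|_{j,\la}\|g\|_{0,\la}+\|f\|_{0,\la}\|g\|_{j,\la}\right).
\end{equation}
Also, if $f_t+v\cdot\n f=g$ on $[0,\tau]$, then
\begin{equation}\label{transp}
\|f(t)\|_{j,\la}\leq C\Big(\|f(0)\|_{j,\la}+\int_0^t\|g\|_{j,\la}\,ds\Big),
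\end{equation}
where $C$ depends only on $n$, $j$ and an upper bound for $\int_0^\tau\|\n v\|_{j,\la}\,ds$. See \cite[Chapters 2 and 3]{bcd}.

Call $S$ a \emph{Schauder multiplier} if it is a Fourier multiplier that annihilates constants and is bounded on $C^{1/2}(\T^n)$. Examples are $T$, the Riesz transforms, and their compositions. The symbol of $S$ is bounded on $\Z^n$. By Bernstein's inequality, $\|Sg\|_\infty\leq C\|g\|_\infty$ whenever $g$ has spectrum in a dyadic annulus. Summing over Littlewood--Paley blocks, we find that $S$ is bounded on each $C^\alpha$, $0<\alpha<1$, and that
\begin{equation}\label{mult}
\|Sf\|_{j,\la}\leq C\log\la\,\|f\|_{j,\la}.
\end{equation}

\begin{lemma}\label{l:local}
There is $c>0$ such that if $\theta_0$ is smooth, of zero mean, and $\tau\log\la\,\|\n\theta_0\|_{0,\la}\leq c$, then \eqref{ase}--\eqref{law} has a unique smooth solution on $[-\tau,\tau]$ with $\theta(0)=\theta_0$. Moreover, $\|\n\theta(t)\|_{j,\la}\leq C_j\|\n\theta_0\|_{j,\la}$ for all $j$.
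\end{lemma}

\begin{proof}
As $T$ is bounded on $L^2$, the energy method gives a unique local smooth solution, which persists while $\n\theta$ and $\n u$ are bounded. Differentiate the equation, integrate along characteristics, and use \eqref{prod} and \eqref{mult}. This gives
$$
\|\n\theta(t)\|_{j,\la}\leq\|\n\theta_0\|_{j,\la}+C_j\log\la\,\Big|\int_0^t\|\n\theta\|_{0,\la}\|\n\theta\|_{j,\la}\,ds\Big|.
$$
The case $j=0$ yields $\|\n\theta(t)\|_{0,\la}\leq2\|\n\theta_0\|_{0,\la}$ if $c$ is small. The other cases follow by Gronwall's inequality.
\end{proof}

We compare solutions at the level of potentials, as in \cite{isett}. For a vector field $J$ define the antisymmetric matrix
$$
\Psi_{il}[J]=\Delta^{-1}(\p_iT_l-\p_lT_i)\diver J.
$$
The map $\Psi$ is a Schauder multiplier, and $\sum_i\p_i\Psi_{il}[J]=T_l[\diver J]$. So for any scalar $g$ and any divergence-free $v$,
\begin{equation}\label{ident}
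\begin{split}
\diver(\Psi[J]\n g)&=T[\diver J]\cdot\n g,\\
\diver(v\cdot\n J-J\cdot\n v)&=v\cdot\n\diver J.
\end{split}
\end{equation}

\begin{lemma}\label{l:stab}
Let $\theta$ be a smooth solution on $[0,\tau]$. Let $\tilde\theta$ be smooth in $x$ and Lipschitz in $t$, with
$$
\tilde\theta_t+T[\tilde\theta]\cdot\n\tilde\theta=\diver F,\qquad \tilde\theta(0)-\theta(0)=\diver J_0.
$$
If $\tau\log\la\,(\|\n\theta\|_{2,\la}+\|\n\tilde\theta\|_{2,\la})\leq1$ at all times, then $\tilde\theta-\theta=\diver J$ with
$$
\|J(t)\|_{2,\la}\leq C\Big(\|J_0\|_{2,\la}+\int_0^\tau\|F\|_{2,\la}\,ds\Big).
$$
The same holds backward in time.
\end{lemma}

\begin{proof}
Let $\tilde u=T[\tilde\theta]$, and solve the linear problem
$$
J_t+\tilde u\cdot\n J=J\cdot\n\tilde u-\Psi[J]\n\theta+F,\qquad J(0)=J_0.
$$
The bound follows from \eqref{prod}--\eqref{mult} and Gronwall's inequality. By \eqref{ident}, both $\diver J$ and $\tilde\theta-\theta$ solve $w_t+\tilde u\cdot\n w+T[w]\cdot\n\theta=\diver F$, with the same data. They coincide by the $L^2$ estimate.
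\end{proof}

\section{Modulated waves}

Fix $\e\in(0,1/10)$ and an integer $N\geq5$. For large $\la$ put
$$
\eta=\la^{-\e},\qquad\bla=\la^{1+\e}.
$$
We consider an integer frequency $\mu$, an amplitude $a$, a gradient bound $G$ and a time $\tau$ subject to
\begin{equation}\label{par}
\bla/\eta\leq\mu\leq\la^2,\qquad1\leq G\leq\la^2,\qquad a\bla\leq G\leq a\mu,\qquad G\tau\leq\eta.
\end{equation}
Note that $\la^{-2}\leq a\leq\la$ and $\tau\leq1$.

We abbreviate $\|\cdot\|_j=\|\cdot\|_{j,\bla}$, taking the supremum in time when appropriate. We write $X\lesssim Y$ if $X\leq C(\log\la)^CY$, and
$$
f=\cO(Y)\quad\text{if}\quad\|f\|_j\lesssim Y\ \text{ for every }j.
$$
The constants may depend on $m$, $\e$, $N$, the order of the norm, and the constants implicit in the hypotheses. They never depend on the parameters in \eqref{par}. Finitely many lower bounds of the same nature will be imposed on $\la$. Observe that $X\lesssim\eta$ implies $X\leq C$. So \eqref{transp} holds with uniform constants, for every $j$, on intervals of length $\tau$ whenever $\n v=\cO(G)$.

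Let $\xi$ be one of the vectors $\xi_l$. Choose $r>0$ and a real even function $\varpi\in C_0^\infty(\R^n\setminus\{0\})$, equal to $1$ on the balls $B_{2r}(\pm\xi)$ and supported where $m$ is smooth. Let $\cK$ be the real Schwartz function with $\int\cK(h)e^{-\ii h\cdot\zeta}dh=\varpi(\zeta)m(\zeta)$. For an integer $k\neq0$ let $P_k$ be the multiplier with symbol $\varpi(\zeta/k\mu)$.

By a \emph{phase} we mean a real function $\Phi$ with $\Phi-\xi\cdot x$ periodic. For periodic $W$ we have the exact formula
\begin{equation}\label{Uk}
TP_k\big[We^{\ii k\mu\Phi}\big]=U_k[\Phi,W]\,e^{\ii k\mu\Phi},
\end{equation}
where
\begin{align*}
U_k[\Phi,W](x)&=\int_{\R^n}\cK(h)\,e^{-\ii\Xi_h(x)}\,W\Big(x-\frac{h}{|k|\mu}\Big)dh,\\
\Xi_h(x)&=\frac{k}{|k|}\int_0^1h\cdot\n\Phi\Big(x-\frac{sh}{|k|\mu}\Big)ds.
\end{align*}
The left side of \eqref{Uk} is divergence-free, so
\begin{equation}\label{divU}
\ii k\mu\,U_k\cdot\n\Phi=-\diver U_k.
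\end{equation}

\begin{lemma}\label{l:micro}
Let $k$ range over a fixed finite set, and let $\n\Phi$, $\n\Phi'$, $W$, $W'$ be $\cO(1)$. Then $U_k[\Phi,W]=\cO(1)$ and
\begin{equation}\label{lipU}
\|U_k[\Phi,W]-U_k[\Phi',W']\|_j\lesssim\|\n(\Phi-\Phi')\|_j+\|W-W'\|_j.
\end{equation}
If in addition $\n\Phi=\xi+\cO(\eta)$, then $g=We^{\ii k\mu\Phi}$ satisfies, for all $j$ and $s$,
\begin{enumerate}
\item $U_k[\Phi,W]=m(k\xi)W+\cO(\eta)$;
\item $\|(1-P_k)g\|_{C^j}+\|T(1-P_k)g\|_{C^j}\lesssim\la^{-s}$;
\item $\|g\|_{j,\mu}\lesssim1$ and $\|\cR g\|_{j,\mu}\lesssim1/\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Xi_h$ is real, and $\|\Xi_h\|_j\leq|h|\|\n\Phi\|_j$. Hence $\|e^{-\ii\Xi_h}\|_j\lesssim(1+|h|)^{j+1}$, and the difference of these factors for two phases has norm $\lesssim(1+|h|)^{j+2}\|\n(\Phi-\Phi')\|_j$. Since $\cK$ decays rapidly, the first two claims follow.

For (1), use \eqref{lipU} to replace $\Phi$ by $\xi\cdot x$. Then replace the translate of $W$ by $W$, at a cost $\lesssim|h|\bla/\mu\leq|h|\eta$ under the integral. What remains is $m(k\xi)W$.

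For large $\la$ we have $|\n\Phi-\xi|\leq r$. If $\zeta\in\Z^n$ and $\varpi(\zeta/k\mu)\neq1$, then $|\zeta-k\mu\xi|\geq2r|k|\mu$. So $V=k\mu\n\Phi-\zeta$ satisfies $|V|\geq c(\mu+|\zeta|)$, while $|\n^iV|\lesssim\mu\bla^i$ for $i\geq1$. Integrating by parts $s'$ times gives
$$
|\hat g(\zeta)|\lesssim\Big(\frac{\bla}{\mu+|\zeta|}\Big)^{s'}.
$$
As $m$ is bounded on $\Z^n$, the left side of (2) is $\lesssim\mu^{n+j}\eta^{s'}$ for large $s'$. This proves (2), because $\mu\leq\la^2$.

The first bound in (3) is the chain rule. The second follows from the first and from (2), since $\cR P_k$ is a convolution with a kernel of $L^1$ norm at most $C/\mu$.
\end{proof}

The next lemma is the core of the construction. It shows that one wave removes one component of the potential of a perturbation, and that the only significant error comes from the derivative of the time cutoff.

\begin{lemma}\label{l:wave}
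Let $c\tau\leq\sigma\leq\tau$ with $c>0$ fixed, and let $\vartheta$ be a smooth solution on $[0,\sigma]$ with $\n\vartheta=\cO(G)$. Let $\chi:[0,\sigma]\to[0,1]$ be Lipschitz, with $\chi(0)=\chi(\sigma)=0$ and $\int\chi^2dt\geq\sigma/2$. Let $Z(x)$ be a vector field with $Z=\cO(\rho)$, where $0<\rho\leq a^2\tau$, and let $1\leq i\leq n$. Then there is a function $\tilde\theta$ of zero mean, smooth in $x$ and Lipschitz in $t$, such that
\begin{enumerate}
\item $\tilde\theta-\vartheta$ equals $\diver Z$ at $t=0$ and $\diver Z'$ at $t=\sigma$, where
$$
Z'_i=\cO(\eta\rho),\qquad\|Z'_l\|_j\lesssim\|Z_l\|_j+\eta\rho\quad\text{for }l\neq i\text{ and all }j;
$$
\item $\|\tilde\theta-\vartheta\|_{j,\mu}\lesssim a$ for all $j$;
\item $\tilde\theta_t+T[\tilde\theta]\cdot\n\tilde\theta=\diver F$ with $\|F(t)\|_{2,\mu}\lesssim|\chi'(t)|\,a/\mu+\la^{-2N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\xi=\xi_i$, $b=(\rho/\tau)^{1/2}\leq a$, $\bar u=T[\vartheta]$ and $D_t=\p_t+\bar u\cdot\n$. We look for $\tilde\theta$ in the form
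$$
\tilde\theta=\vartheta+w+\chi\,(\cW-\langle\cW\rangle),\qquad w=\diver J,\qquad\cW=\sum_{k\neq0}W_ke^{\ii k\mu\Phi}.
$$
Here $\langle\cW\rangle$ is the spatial mean, the sum is finite, and $W_{-k}=\overline{W_k}$. Write
$$
v=T[w],\qquad U_k=U_k[\Phi,W_k],\qquad E=\sum_kT(1-P_k)\big[W_ke^{\ii k\mu\Phi}\big],
$$
so that $T[\cW]=\sum_kU_ke^{\ii k\mu\Phi}+E$. Define
\begin{align*}
\cE_J&=D_tJ-J\cdot\n\bar u+\Psi[J]\n\vartheta+wv+\chi^2\sum_kW_{-k}U_k,\\
\cE_\Phi&=D_t\Phi+v\cdot\n\Phi,\\
\cE_k&=D_tW_k+v\cdot\n W_k+U_k\cdot\n(\vartheta+w)\\
&\qquad+\chi\sum_{k'+k''=k}\Big(U_{k'}\cdot\n W_{k''}-\frac{k''}{k'}W_{k''}\diver U_{k'}\Big),
\end{align*}
where all of $k,k',k''$ are nonzero.

By \eqref{divU}, the product $U_{k'}e^{\ii k'\mu\Phi}\cdot\n(W_{k''}e^{\ii k''\mu\Phi})$ equals the last bracket times $e^{\ii(k'+k'')\mu\Phi}$. When $k''=-k'$, that bracket is $\diver(W_{-k'}U_{k'})$. Using also \eqref{ident}, we obtain the identity
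\begin{equation}\label{resid}
\begin{split}
\tilde\theta_t+T[\tilde\theta]\cdot\n\tilde\theta={}&\chi'\cW+\diver\cE_J+\chi\sum_k\big(\cE_k+\ii k\mu\,\cE_\Phi W_k\big)e^{\ii k\mu\Phi}\\
&+\chi E\cdot\n\tilde\theta-(\chi\langle\cW\rangle)'.
\end{split}
\end{equation}
The point is that the large parameter $\mu$ does not appear as a factor in $\cE_J$, $\cE_\Phi$ or $\cE_k$.

We now solve $\cE_J=\cE_\Phi=\cE_k=0$ approximately. Let
$$
\rho'=\rho+2\|Z_i\|_\infty,\qquad\Gamma=\int_0^\sigma\chi^2dt,\qquad A=\Big(\frac{Z_i+\rho'}{2\Gamma}\Big)^{1/2}.
$$
Since $Z_i+\rho'\geq\rho$ and $Z_i+\rho'=\cO(\rho)$, we have $A=\cO(b)$. The initial data are
$$
J=Z,\qquad\Phi=\xi\cdot x,\qquad W_{\pm1}=A,\qquad W_k=0\ \text{ for }|k|>1.
$$
Let $J^0,\Phi^0,A^0$ solve $D_tJ^0=0$, $D_t\Phi^0=0$, $D_tA^0=0$ with data $Z$, $\xi\cdot x$, $A$. From $D_t\n\Phi^0=-(\n\bar u)^\top\n\Phi^0$ we get $\n\Phi^0=\xi+\cO(\eta)$. Introduce the normalized unknown
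$$
Y=\Big(\frac{\bla}{b}J,\ \bla(\Phi-\Phi^0),\ \Big(\frac{W_k}{b}\Big)_{k\neq0}\Big).
$$
Its initial value is $\cO(1)$, because $\bla\rho/b=\bla b\tau\leq\eta$. The system takes the form $D_tY=G\,\cF(t,Y)$.

Suppose that $Y=\cO(1)$ has a bounded number of harmonics. Then $w$, $v$, $W_k$, $U_k$ are $\cO(b)$, and $\n\Phi=\cO(1)$. Apart from the $D_t$ terms, the terms of $\cE_J$, $\cE_\Phi$, $\cE_k$ are therefore
$$
\cO(bG/\bla+b^2),\qquad\cO(b),\qquad\cO(bG+b^2\bla),
$$
respectively. As $b\bla\leq G$, this says that $\cF(t,Y)=\cO(1)$. Each term is a product of factors that are either affine in $Y$ or covered by \eqref{lipU}, and at most two derivatives of $Y$ occur. Hence, for two such arguments,
\begin{equation}\label{lipF}
\|\cF(t,Y)-\cF(t,Y')\|_j\lesssim\|Y-Y'\|_{j+2}.
\end{equation}

Define Picard iterates, all with the above data, by
$$
D_tY^0=0,\qquad D_tY^{\nu+1}=G\,\cF(t,Y^\nu).
$$
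They keep the symmetry $W_{-k}=\overline{W_k}$, and $Y^\nu$ only has harmonics $|k|\leq2^\nu$. By \eqref{transp}, \eqref{lipF} and $G\tau\leq\eta$, induction on $\nu$ gives
\begin{equation}\label{picard}
Y^\nu=\cO(1),\qquad Y^{\nu+1}-Y^\nu=\cO(\eta^{\nu+1}).
\end{equation}
We stop at $\nu_*=\lceil(2N+5)/\e\rceil$, and define $\tilde\theta$ by $Y^{\nu_*}$.

By \eqref{picard}, every iterate has $\n\Phi=\xi+\cO(\eta)$, $W_{\pm1}=A^0+\cO(\eta b)$, and $W_k=\cO(\eta b)$ for $|k|>1$. So Lemma \ref{l:micro} applies, and its part (3) gives our claim (2).

Next, $D_tY^{\nu_*}-G\cF(t,Y^{\nu_*})=\cO(G\eta^{\nu_*})$. The two terms of \eqref{resid} that contain the $\cE$'s thus have $\|\cdot\|_{2,\mu}$ norm $\lesssim\mu bG\eta^{\nu_*}\leq\la^{-2N}$. The term containing $E$ obeys the same bound by Lemma \ref{l:micro}(2). The left side of \eqref{resid} has zero mean, so we may take $F$ to be its image under $\cR$. The last term of \eqref{resid} then drops out, and $\|\cR\cW\|_{2,\mu}\lesssim a/\mu$. This proves (3).

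It remains to follow $J$. By Lemma \ref{l:micro}(1), for every iterate,
$$
\sum_kW_{-k}U_k=(A^0)^2\big(m(\xi)+m(-\xi)\big)+\cO(\eta b^2)=2(A^0)^2e_i+\cO(\eta b^2).
$$
Suppose that $J^\nu=\cO(\rho)$, as is the case for $\nu=0$. Then the terms $J\cdot\n\bar u$, $\Psi[J]\n\vartheta$ and $wv$, evaluated on this iterate, are $\cO(G\rho+\bla^2\rho^2)=\cO(\eta b^2)$. Since $D_tA^0=0$, \eqref{transp} gives
$$
J^{\nu+1}(t)=J^0(t)-2\Big(\int_0^t\chi^2ds\Big)(A^0(t))^2e_i+\cO(\eta\rho).
$$
In particular $J^{\nu+1}=\cO(\rho)$, so the formula holds for all iterates. The identity $2\Gamma(A^0)^2=J^0_i+\rho'$ holds at $t=0$ and is preserved by transport. Therefore
$$
Z':=J^{\nu_*}(\sigma)+\rho'e_i=\sum_{l\neq i}J^0_l(\sigma)e_l+\cO(\eta\rho).
$$
The vector $\rho'e_i$ is constant and $\chi$ vanishes at both endpoints, so (1) follows from \eqref{transp}.
\end{proof}

\section{Temporal considerations}

A \emph{broken solution with step $\tau$} is a function that agrees, on each interval $[t_0,t_0+\tau)$ with $t_0\in\tau\Z$, with a smooth solution of zero mean defined on the closure of that interval. Its jump at $t_0$ is $[\theta](t_0)=\theta(t_0)-\theta(t_0-)$, and the \emph{size} of the jump is $|[\theta](t_0)|_*$. Across a point with zero jump a broken solution is smooth, by uniqueness.

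We now trade one jump for a few smaller jumps and many negligible ones.

\begin{proposition}\label{p:step}
Given $\e$ and $N$, there exist $K$, $\la_*$ and constants $C_j$ with the following property. Let $\la\geq\la_*$, assume \eqref{par}, and let a time $\tau'$ and an integer $M\geq1$ be such that $\tau/\tau'$ is a power of two and
\begin{equation}\label{par2}
a\mu\tau'\leq\eta,\qquad M\tau'\leq\eta\tau,\qquad M\leq\la.
\end{equation}
Let $\theta$ be a broken solution with step $\tau$ such that $\|\n\theta(t)\|_{K,\la}\leq G$ for all $t$, and suppose that its jump at $t_0$ has size at most $a^2\tau$. Then $\theta$ can be changed on $I=[t_0,t_0+\tau/2)$ to a broken solution $\theta'$ with step $\tau'$ such that
\begin{enumerate}
\item $\|\theta'-\theta\|_{1,\mu}\leq\la^\e a$ on $I$;
\item $\|\n\theta'\|_{j,\mu}\leq C_j(\log\la)^{C_j}a\mu$ on $I$, for all $j$;
\item the jumps of $\theta'$ in $\bar I$ have size at most $\la^{-N}$, with at most $\la^\e M$ exceptions, and the exceptional jumps have size at most $\la^\e a/(M\mu)$.
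\end{enumerate}
\end{proposition}

\begin{proof}
We first mollify, in order to have bounds on all derivatives. Let $P$ be the multiplier with symbol $\varpi_0(\zeta/\bla)$, where $\varpi_0\in C_0^\infty(\R^n)$ is real, even, and equal to $1$ near the origin. Take $K=\lceil(2N+5)/\e\rceil$. For $g=\theta(t_0)$ and for $g=\theta(t_0-)$ we have $\n Pg=\cO(G)$ and
\begin{equation}\label{moll}
\|g-Pg\|_{C^3}\leq C\bla^{2-K}\|\n^{K+1}g\|_\infty\leq C\bla^2G\eta^K\leq C\la^{-2N}.
\end{equation}
Let $\vartheta$ be the solution on $\bar I$ with $\vartheta(t_0)=P\theta(t_0)$. By Lemma \ref{l:local} it exists and $\n\vartheta=\cO(G)$. By Lemma \ref{l:stab} at frequency $\bla$,
\begin{equation}\label{J1}
\theta-\vartheta=\diver J_1,\qquad\|J_1\|_2\lesssim\la^{-2N}\quad\text{on }\bar I.
\end{equation}
Write $[\theta](t_0)=\diver J_0$ with $\|J_0\|_\infty\leq2a^2\tau$, and put $Z=-PJ_0$. Then
$$
Z=\cO(a^2\tau),\qquad P\theta(t_0-)=\vartheta(t_0)+\diver Z.
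$$

Fix an integer $R$ with $2^R\geq n\lceil(2N+2)/\e\rceil$, and divide $\bar I$ into $2^R$ intervals of length $\sigma=2^{-R-1}\tau$. For large $\la$, \eqref{par2} shows that $\sigma/\tau'$ is an integer and is at least $4M$. On each of these intervals let $\chi$ rise linearly from $0$ to $1$ in time $M\tau'$, stay equal to $1$, and fall linearly to $0$ during the last $M\tau'$.

Apply Lemma \ref{l:wave} on these intervals in succession, with $i$ running cyclically through $1,\dots,n$, and use each $Z'$ as the next $Z$. During one cycle we keep $\rho$ fixed. By part (1) of that lemma, a cycle turns the bound $Z=\cO(\rho)$ into $Z=\cO(\eta\rho)$, so the next cycle can be run with $\eta\rho$ in place of $\rho$. We start from $\rho=a^2\tau\leq\la^2$, and the number of applications depends only on $n$, $\e$, $N$. The result is a function $\tilde\theta$ on $\bar I$, Lipschitz in time, which satisfies (2) and (3) of Lemma \ref{l:wave} and
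\begin{equation}\label{ends}
\tilde\theta(t_0)=P\theta(t_0-),\qquad(\tilde\theta-\vartheta)(t_0+\tau/2)=\diver Z'',\quad Z''=\cO(\la^{-2N}).
\end{equation}
In particular, $\|\n\tilde\theta\|_{j,\mu}\lesssim G+a\mu\lesssim a\mu$ for all $j$.

On each interval $[t_1,t_1+\tau')\subset I$ with $t_1\in\tau'\Z$, let $\theta'$ be the exact solution with $\theta'(t_1)=\tilde\theta(t_1)$. Since $a\mu\tau'\leq\eta$, Lemmas \ref{l:local} and \ref{l:stab} apply at frequency $\mu$. The first gives (2). The second gives
\begin{equation}\label{J2}
\tilde\theta-\theta'=\diver J_2,\qquad\|J_2\|_{2,\mu}\lesssim\frac a\mu\int_{t_1}^{t_1+\tau'}|\chi'|\,dt+\la^{-2N}.
\end{equation}
The integral equals $1/M$ on $2^{R+1}M$ of these intervals and vanishes on the rest. Note also that $\la^{-2N}\leq\la^{-5}\leq a/(M\mu)$.

The jump of $\theta'$ at $t_0$ is bounded by \eqref{moll}, and the jumps inside $I$ by \eqref{J2}. The jump at $t_0+\tau/2$ is bounded by \eqref{J1}, \eqref{ends} and \eqref{J2}. This proves (3), once $\la$ is so large that $\la^\e$ absorbs the constants and logarithms. Finally, (1) follows from \eqref{J1}, \eqref{J2} and Lemma \ref{l:wave}(2).
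\end{proof}

\section{Energy considerations}

Here we prove Proposition \ref{p:rigid}. Let a subscript $r$ denote standard mollification in $x$ at scale $r$. Let $\omega(t,r)$ be the sum of the moduli of continuity of $\theta(t)$ and $u(t)$ at that scale. The commutator estimate of \cite{cet} reads
\begin{equation}\label{flux}
\Big|\frac{d}{dt}\|\theta_r\|_{L^2}^2\Big|=2\,\Big|\int\big((\theta u)_r-\theta_ru_r\big)\cdot\n\theta_r\,dx\Big|\leq C\,\frac{\omega(t,r)^3}{r}.
\end{equation}
In case (a) the right side tends to zero in $L^1_t$.

In case (b) we have $\omega\leq\min\{Cr^\beta,h(t)r^\alpha\}$ with $h\in L^p$. Since $\beta(3-p)+\alpha p=1$, the right side of \eqref{flux} is at most $Ch(t)^p$. Since $\alpha>1/3$, it tends to zero for a.e.\ $t$. Dominated convergence applies.

In case (c) let $H(t)=\|\theta(t)\|_{L^2}^2$. Then $|H-\|\theta_r\|^2_{L^2}|\leq Cr^{2\beta}$, so \eqref{flux} gives
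$$
|H(t)-H(s)|\leq Cr^{2\beta}+C|t-s|\,r^{3\beta-1}.
$$
Taking $r=|t-s|^{1/(1-\beta)}$ shows that $H$ is H\"older continuous with exponent $2\beta/(1-\beta)$. It therefore maps the singular set to a Lebesgue null set. It is also locally constant off that set. So the range of $H$ is an interval of measure zero, that is, a point.

\section{Conclusion of the proof}

We first prove Theorem \ref{t:h} by iterating Proposition \ref{p:step}. To obtain all the exponents with one solution, we let $\e$ and $N$ vary slowly with the stage.

\smallskip
\emph{The first approximation.} Let $\tau_0$ be a small negative power of two. On each interval $[t_0,t_0+\tau_0)\subset[0,1]$ of the grid $\tau_0\Z$, let $\theta_0$ be the solution with terminal value $f(t_0+\tau_0)$, and set $\theta_0(1)=f(1)$. By Lemmas \ref{l:local} and \ref{l:stab} with $\la=2$, this is a broken solution with
$$
\|\n\theta_0\|_{j,2}\leq C_j(f)\quad\text{for all }j,
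$$
whose jumps have size at most $a_1^2\tau_0$. The constants $C_j(f)$ and $a_1\geq1$ do not depend on $\tau_0$. In fixed neighborhoods of $t=0$ and $t=1$ we have $\theta_0=f$.

\smallskip
\emph{Parameters.} Let $\kappa_0$ be a large absolute integer. For an integer $\kappa\geq\kappa_0$ let $K(\kappa)$, $\la_*(\kappa)$, $C_j(\kappa)$ be given by Proposition \ref{p:step} with $\e=\kappa^{-2}$ and $N=\kappa$. Choose $L(\kappa)\geq\la_*(\kappa)$ such that, for all $\la\geq L(\kappa)$, the number $\la^{1/\kappa^2}$ exceeds each of
\begin{equation}\label{thresh}
2,\quad\log\la,\quad C_{K(\kappa)}(f),\quad C(\log\la)^C\ \text{ for }C=C_{K(\kappa)}(\kappa'),\ \kappa_0\leq\kappa'\leq\kappa.
\end{equation}
Starting from a large integer $\la_0\geq L(\kappa_0)$, define
$$
\la_{q+1}=\lceil\la_q^{1+1/\kappa_q}\rceil,\qquad
\kappa_{q+1}=\begin{cases}\kappa_q+1&\text{if }\la_{q+1}\geq L(\kappa_q+1),\\ \kappa_q&\text{otherwise.}\end{cases}
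$$
Then $\la_q\geq L(\kappa_q)$ for all $q$, and $\kappa_q\to\infty$. Put $\e_q=\kappa_q^{-2}$ and $\Lambda_q=\la_{q+1}/\la_q$. Let $\beta_q$ be the point of $[\kappa_q^{-1/2},\frac13-\kappa_q^{-1/2}]$ nearest to $\beta$. With $a_1$ as above, define for $q\geq0$
$$
a_{q+1}=a_q\Lambda_q^{-\beta_q},\qquad G_q=a_q\la_q^{1+\e_q}.
$$
Let $\tau_q$ be the largest power of two not exceeding $\la_q^{-\e_q}/G_q$, and set
$$
\delta_q=a_{q+1}^2\tau_q,\qquad M_q=\Big\lceil\frac{\la_q^{\e_q}a_{q+1}}{\la_{q+1}\delta_{q+1}}\Big\rceil.
$$
The sequence $a_q\la_q$ increases, and $\la_q^{-1/3}\leq a_q\leq a_1\la_q^{1/\kappa_0}$. So for large $\la_0$,
\begin{equation}\label{crude}
1\leq G_q\leq\la_q^2,\qquad\tau_0\leq1/\la_0,\qquad\tau_{q+1},\ \delta_{q+1}\geq\la_q^{-2}.
\end{equation}

Write $X\approx Y$ if $\la_q^{-C\e_q}\leq X/Y\leq\la_q^{C\e_q}$ with an absolute constant $C$. Since $\kappa_{q+1}\leq\kappa_q+1$, we have $\Lambda_{q+1}\approx\Lambda_q\approx\la_q^{1/\kappa_q}$ and $|\beta_{q+1}-\beta_q|\leq1/\kappa_q$. Hence
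\begin{equation}\label{ratios}
\frac{\tau_q}{\tau_{q+1}}\approx\Lambda_q^{1-\beta_q},\qquad M_q\approx\Big(\frac{a_{q+1}}{a_{q+2}}\Big)^2\approx\Lambda_q^{2\beta_q}.
\end{equation}
Both $\Lambda_q^{\beta_q}$ and $\Lambda_q^{1-3\beta_q}$ are at least $\la_q^{\kappa_q^{-3/2}}$, and this dominates $\la_q^{C\e_q}$ when $\kappa_0$ is large. It follows that $\tau_{q+1}\leq\tau_q/4$, and that \eqref{par} and \eqref{par2} hold for
$$
(\la,\mu,a,G,\tau,\tau',M)=(\la_q,\la_{q+1},a_{q+1},G_q,\tau_q,\tau_{q+1},M_q),\qquad\e=\e_q.
$$
The only condition that is not immediate is $M\tau'\leq\eta\tau$. It follows from \eqref{ratios}, and this is where $\beta_q<1/3$ is used. As $q\to\infty$,
\begin{equation}\label{asym}
\la_{q+1}=\la_q^{1+o(1)},\qquad a_q=\la_q^{-\beta+o(1)},\qquad\tau_q=\la_q^{\beta-1+o(1)}.
\end{equation}

\smallskip
\emph{The iteration.} We construct broken solutions $\theta_q$ with step $\tau_q$, all of whose jumps have size at most $\delta_q$. Each nonzero jump is labelled \emph{active} or \emph{dormant}, and those of $\theta_0$ are active.

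At stage $q$ we apply Proposition \ref{p:step}, with $N=\kappa_q$, to all active jumps of $\theta_q$ and to those dormant jumps whose size exceeds $\delta_{q+1}$. We say that these jumps are \emph{treated} at stage $q$. The intervals $\bar I$ are disjoint and each contains only one point of $\tau_q\Z$. So the changes do not interfere, and untreated jumps stay as they are. The result is $\theta_{q+1}$. The new exceptional jumps are labelled active, and the other new jumps dormant. By the choice of $M_q$ and by \eqref{crude}, all jumps of $\theta_{q+1}$ have size at most $\delta_{q+1}$.

We must check the hypothesis $\|\n\theta_q(t)\|_{K(\kappa_q),\la_q}\leq G_q$. The function $\theta_q(t)$ either equals $\theta_0(t)$ or was produced at a stage $q'<q$. In the second case it satisfies Proposition \ref{p:step}(2), with $a\mu=a_{q'+1}\la_{q'+1}\leq a_q\la_q$ and $\mu\leq\la_q$. In both cases the bound follows from \eqref{thresh}.

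\smallskip
\emph{Counting the jumps.} Let $\cN_q$ be the number of jumps treated at stage $q$. We claim that
\begin{equation}\label{count}
\cN_q\leq\la_q^{2\beta+o(1)}.
\end{equation}
A dormant jump treated at stage $q+1$ has size greater than $\delta_{q+2}\geq\la_{q+1}^{-2}$. It was therefore created at a stage $q'$ with $\la_{q'}^{\kappa_{q'}}<\la_{q+1}^2$. Let $q^*$ be the largest index with this property, and note that $q^*\to\infty$ as $q\to\infty$. All such jumps lie in $\tau_{q^*+1}\Z\cap(0,1)$, so by \eqref{crude} their number is at most
$$
\la_{q^*}^2\leq\la_{q+1}^{4/\kappa_{q^*}}=\la_{q+1}^{o(1)}.
$$
Thus $\cN_{q+1}\leq\la_q^{\e_q}M_q\cN_q+\la_{q+1}^{o(1)}$. Fix $s>2\beta$. By \eqref{ratios} and $\Lambda_q\geq2^{\kappa_q}$, we have $\la_q^{\e_q}M_q\leq\frac12\Lambda_q^s$ for large $q$. Consequently
$$
\cN_{q+1}\la_{q+1}^{-s}\leq\tfrac12\,\cN_q\la_q^{-s}+1
$$
for large $q$, which proves \eqref{count}.

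\smallskip
\emph{Convergence.} Let $S$ be the identity or any Schauder multiplier. By Proposition \ref{p:step}(1) and \eqref{mult},
\begin{equation}\label{incr}
\|S(\theta_{q+1}-\theta_q)(t)\|_{1,\la_{q+1}}\leq C\omega_q,\qquad\omega_q:=\la_q^{2\e_q}a_{q+1}.
\end{equation}
Since $\omega_{q+1}/\omega_q\approx\Lambda_q^{-\beta_q}$, we have $\omega_{q+1}\leq\omega_q/2$. Hence $\theta_q\to\theta$ and $S\theta_q\to S\theta$ uniformly. We put $u=T[\theta]$.

The jumps of $\theta_q$ have total size at most $\delta_q/\tau_q=a_{q+1}^2$. So for every test function $\psi$ on $(0,1)\times\T^n$,
$$
\Big|\iint\theta_q\big(\psi_t+T[\theta_q]\cdot\n\psi\big)\,dx\,dt\Big|\leq Ca_{q+1}^2\|\n\psi\|_\infty\to0,
$$
and $(\theta,u)$ is a weak solution. Being a uniform limit, $S\theta$ is right-continuous and has left limits in $C(\T^n)$. Its jumps are limits of the jumps of $S\theta_q$, which tend to zero as distributions. So $S\theta$ is continuous.

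The difference $\theta_{q+1}-\theta_q$ vanishes outside a set of times of measure at most $\cN_q\tau_q\leq\la_q^{3\beta-1+o(1)}$. By \eqref{asym}, \eqref{incr} and interpolation, for $0<\alpha<1$,
$$
\|S(\theta_{q+1}-\theta_q)\|_{L^p_tC^\alpha_x}\leq\la_q^{\alpha-\beta-(1-3\beta)/p+o(1)}.
$$
This is summable in the range stated in (2).

For $0<\alpha<\beta$, both $S\theta$ and $S(\theta u)$ lie in $L^\infty_tC^\alpha_x$, and $\p_tS\theta=-\diver S(\theta u)$. Mollifying in $x$ at scale $r$ gives $\|S\theta(t)-S\theta(s)\|_\infty\leq Cr^\alpha+C|t-s|r^{\alpha-1}$. The choice $r=|t-s|$ completes the proof of (1).

\smallskip
\emph{The singular set.} Since $\delta_q\to0$, every nonzero jump is treated at some stage. Suppose that a jump at $t_0$ is treated at stage $q$. Then the changes caused by it and by all its descendants take place within
\begin{equation}\label{desc}
\Big[t_0,\ t_0+\tfrac12\sum_{q'\geq q}\tau_{q'}\Big]\subset\big[t_0,\ t_0+\tfrac23\tau_q\big].
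\end{equation}
Let $\Sigma_Q$ be the union of the intervals on the right over the finitely many jumps of $\theta_Q$. Outside $\Sigma_Q$ we have $\theta=\theta_Q$, which is smooth there. So $S\theta$ is smooth outside the compact set $\Sigma=\bigcap_Q\Sigma_Q$. If $s>2\beta/(1-\beta)$, then the $s$-th powers of the lengths of the intervals forming $\Sigma_Q$ add up to at most
$$
\sum_{q\geq Q}\cN_q\tau_q^s\leq\sum_{q\geq Q}\la_q^{2\beta-s(1-\beta)+o(1)},
$$
which tends to zero as $Q\to\infty$. This proves (3).

By \eqref{desc}, $\theta=f$ near $t=0$ and $t=1$. Moreover, $\theta=\theta_0$ inside the last third of each interval of the initial grid. By continuity, $\theta=f$ at all times in $\tau_0\Z\cap[0,1]$. The equation and \eqref{incr} now give
$$
|\theta(t)-f(t)|_*\leq\tau_0\big(\|\theta u\|_\infty+\|\cR f_t\|_\infty\big)\leq C\la_0^{4\e_0-1},
$$
with $C$ independent of $\la_0$. This is less than $\varrho$ for large $\la_0$, and Theorem \ref{t:h} is proved. Note that we have obtained (1)--(3) for $S\theta$, where $S$ is any Schauder multiplier.

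\smallskip
\emph{Reduction to a plane.} Assume finally the hypotheses of Theorem \ref{t:main}. Let $B$ be an integer $n\times2$ matrix whose columns span $\Pi$, and let $S$ be the $\R^n$-valued multiplier on $\T^2$ with symbol $m(B\zeta)$. By (i), it is a Schauder multiplier. If $\theta(t,x)=\Theta(t,B^\top x)$, then $u(t,x)=(S\Theta)(t,B^\top x)$. Moreover, $(\theta,u)$ is a weak solution provided that $\Theta$ solves the two-dimensional equation with symbol
$$
\tilde m(\zeta)=B^\top m(B\zeta).
$$
This symbol is orthogonal to $\zeta$. By (ii) there is an open cone on which $\tilde m$ is smooth and $\re\tilde m\neq0$. At two non-parallel integer vectors of this cone, the values of $\re\tilde m$ are nonzero and orthogonal to those vectors, so they form a basis of $\R^2$.

Thus Theorem \ref{t:h} applies to $\tilde m$. Take any nonzero smooth $f$ of zero mean with compact support in $(0,1)\times\T^2$, and take $\varrho<\sup_t|f(t)|_*$. The resulting solution $\Theta$ is nonzero and extends by zero to all times. Both $\Theta$ and $S\Theta$ have properties (1)--(3), and hence so do $\theta$ and $u$. Theorem \ref{t:main} follows.

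\end{document}
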